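\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\m}{{\mathfrak m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
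\DeclareMathOperator{\Spec}{Spec}

\title{$SU(n)$-skein algebras of surfaces are free and have no zero divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any $n\geq 2$ and any compact connected oriented surface $F$, we prove that the $SU(n)$-skein module of $F\times I$, built from webs labeled by exterior powers, is free over $\Z[t^{\pm1}]$. Furthermore, we prove that the skein algebra of $F$ has no zero divisors over any integral domain and for any value of $t$, including all roots of unity. For closed surfaces this answers the $sl_n$ case of a question of Baseilhac, Faitg and Roche. Both statements hold for Sikora's skein modules of $n$-valent webs once $[n]!$ is inverted. Finally, we show that for $n\geq4$ his modules are not flat over $\Z[t^{\pm1}]$ itself, unless $F$ is a disc or a sphere.
\end{abstract}

\maketitle

\section{Introduction}

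The main theorem of \cite{Si} says that a short list of skein relations determines a unique isotopy invariant of $n$-webs in $\mathbb R^3$, with values in $\Z[t^{\pm1}]$, where $t^n=q$. Equivalently, the $SU(n)$-skein module of a ball is free of rank one. We extend this result from the ball to all thickened surfaces $F\times I$. Their skein modules are algebras which quantize the $SL_n$-character varieties of surfaces.

For $n=2$ these modules are free, \cite{Pr}, and the algebras have no zero divisors, \cite{PS}. For $n=3$ they have a basis of non-elliptic webs, \cite{SW}; see \cite{SuW} for coordinates on that basis for closed surfaces. These results rest on explicit bases of diagrams, which are not available for general $n$. There, algebraic methods have been successful for surfaces which are not closed. The stated skein algebras of bordered surfaces are free, \cite{LS}, and are domains, \cite{LY}. For generic $q$ the skein algebra of a punctured surface is a Noetherian domain, \cite{BFR}, and the algebra of the torus is described in \cite{GJV}. Baseilhac, Faitg and Roche point out that it is open whether the skein algebra of a closed surface is a domain, even for generic $q$, \cite[\S1.1]{BFR}. As far as we know, freeness over $\Z[t^{\pm1}]$ for closed surfaces has been open for all $n\geq4$.

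We prove both properties for every $n$ and every surface, with no restriction on $t$ or on the characteristic.

\subsection{The skein modules}

Let $\A=\Z[t^{\pm1}]$, $q=t^n$, and let $V$ be the defining representation of quantum $sl_n$ over $\A$, with the ribbon structure of \cite[\S2]{Si}. Let $\cT$ be the category whose objects are tensor products of the exterior powers $V_i=\bigwedge^iV$ and whose morphisms are all equivariant maps. It is generated by the trivalent webs of Murakami-Ohtsuki-Yamada, and its presentation by Cautis, Kamnitzer and Morrison is valid over $\A$, \cite{CKM,El}.

For an oriented $3$-manifold $M$, let $\cK_n(M)$ be the $\A$-module spanned by $\cT$-labeled ribbon graphs in $M$, modulo all relations which hold in a ball under the Reshetikhin-Turaev functor. For a commutative ring $R$ with an invertible element $t$, let $\cK_n(M;R,t)=\cK_n(M)\otimes_\A R$. If $M=F\times I$, then stacking makes this module an algebra.

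\begin{theorem}[Proof in Sections \ref{s_lead}, \ref{s_main} and \ref{s_torus}]\label{main}
Let $n\geq2$ and let $F$ be a compact connected oriented surface, with or without boundary.
\begin{enumerate}
\item[\rm(i)] $\cK_n(F\times I)$ is a free $\Z[t^{\pm1}]$-module.
\item[\rm(ii)] For every integral domain $R$ and every invertible $t\in R$, the algebra $\cK_n(F\times I;R,t)$ has no zero divisors.
\end{enumerate}
\end{theorem}

For closed surfaces our proof does not produce an explicit basis.

\subsection{Skein modules of $n$-valent webs}

Let $\cS_n(M;R,t)$ be the skein module of \cite[\S3.1]{Si}, in which all edges are labeled by $V$. If $[n]!$ is invertible, then $V_i$ is a summand of $V^{\otimes i}$, and the relations of \cite{Si} generate all relations in a ball, by a theorem of Poudel, \cite{Po}. Hence $\cS_n(M;R,t)=\cK_n(M;R,t)$ for $R=\A[1/[n]!]$, and so for every algebra over that ring.

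\begin{corollary}
If $[n]!$ is invertible in $R$, then $\cS_n(F\times I;R,t)$ is a free $R$-module. If, in addition, $R$ is an integral domain, then this algebra has no zero divisors.
\end{corollary}

For $n=2,3$ the module $\cS_n(F\times I;\A,t)$ is free without any localization, \cite{Pr,SW}. The next result shows that this fails for all other $n$. Therefore the higher exterior powers in Theorem \ref{main} cannot be dispensed with.

\begin{proposition}[Proof in Section \ref{s_torsion}]\label{torsion}
If $n\geq4$ and $F$ is neither a disc nor a sphere, then $\cS_n(F\times I;\Z,1)$ has $\Z$-torsion. Consequently, $\cS_n(F\times I;\Z[t^{\pm1}],t)$ is not flat over $\Z[t^{\pm1}]$.
\end{proposition}

\subsection{The method of proof}

We cut a closed surface of genus $\geq2$ along a separating curve. The two pieces and the curve give rise to algebras $A_1$, $A_2$ and $B$, and the skein algebra acts on the bimodule $Q=A_1\otimes_BA_2$. We show that this action is faithful and that every nonzero endomorphism which it produces is injective. It is enough to study $Q$ in positive characteristic, where $t$ is a root of unity. There $Q$ turns out to be a Cohen-Macaulay module over a classical representation variety, and a valuation shows that its generic fiber is simple.

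The algebras $A_i$, $B$ and their use for gluing come from \cite{BBJ,GuJS}, and filtrations similar to ours appear in \cite{BFR,LY,Ca}. The quantum Frobenius map was applied to closed surfaces in \cite{GJS}; cf.\ also \cite{KLW}. Section \ref{s_res} is inspired by arguments on good filtrations of classical representation schemes in \cite{Zh} and \cite[Ch.~VIII]{FS}. The torus requires a different proof, which uses the relation between annular webs and quantum affine algebras found in \cite{CK}.

\section{Preliminaries for the proofs}

Throughout, $d=n^2-1$ and $K$ denotes a field with a chosen invertible element $t$. A subscript, as in $Q_K$, denotes base change. We omit it when the ground ring is clear.

\subsection{Comodules}

Let $H=\cO_q(SL_n)$. Representations are $H$-comodules, and $\Inv M=\Hom(\mathbf 1,M)$. Let $\Lambda$ be the weight lattice, $\lambda^*=-w_0\lambda$, and let $\hgt\lambda=\langle\lambda,2\rho^\vee\rangle\in\Z$ be the height. For dominant $\lambda=\sum\lambda_i\omega_i$, let $\nabla(\lambda)$ be the dual Weyl module and let $T_\lambda=V_{n-1}^{\otimes\lambda_{n-1}}\otimes\dots\otimes V_1^{\otimes\lambda_1}$. A comodule is \emph{$\nabla$-filtered} if it has an exhaustive ascending filtration with quotients of the form $\nabla(\lambda)$. The following facts are standard over $\A$ and over fields, \cite{APW,Do,Lu}.

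\begin{enumerate}
\item[(F1)] Objects of $\cT$ are $\nabla$-filtered, and so are tensor products of $\nabla$-filtered comodules. If $X\in\cT$ and $M$ is $\nabla$-filtered, then $\Ext^{>0}(X,M)=0$, and $\Hom(X,M)$ is free and commutes with base change.
\item[(F2)] There is a surjection $T_\lambda\to\nabla(\lambda)$ whose kernel is $\nabla$-filtered and has weights of height $<\hgt\lambda$.
\item[(F3)] The matrix coefficients of objects of $\cT$ with weights of height $\leq N$ span a sub-bicomodule $H_{\le N}$. These exhaust $H$, and $H_{\le N}/H_{\le N-1}=\bigoplus_{\hgt\lambda=N}\nabla(\lambda^*)\boxtimes\nabla(\lambda)$.
\item[(F4)] Over a field, every finite dimensional comodule is isomorphic in the derived category to a bounded complex of summands of finite sums of objects of $\cT$.
\item[(F5)] The braiding sends a product of weight vectors $x\otimes y$ to a power of $t$ times $y\otimes x$, plus terms in which a nonzero sum of positive roots is transferred from the weight of one vector to that of the other. The direction of the transfer is always the same.
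\end{enumerate}

By (F1), (F2) and induction, a $\nabla$-filtered comodule of finite rank with weights of height $\leq N$ is a quotient of a finite sum of $T_\lambda$'s with $\hgt\lambda\le N$, with a $\nabla$-filtered kernel. We call this a \emph{cover}.

Let $T\in\cT$ have weights of height $\leq N$. Its top quotient $\bigoplus_{\hgt\lambda=N}\nabla(\lambda)^{m_\lambda}$ is also a quotient of $\bigoplus T_\lambda^{m_\lambda}$. We lift both quotient maps and then cover the kernel in $T$. This shows:
\begin{equation}\label{id}
\text{$id_T$ is a sum of maps factoring through comodules $T_\lambda$ with $\hgt\lambda\leq N$.}
\end{equation}

Over a field, call $M$ \emph{good} if $\Ext^{>0}(X,M)=0$ for all $X\in\cT$. A map from a bounded complex as in (F4) to a good $M$ is represented by a chain map. Hence a good comodule is the sum of images of objects of $\cT$. Furthermore, for each finite dimensional $Y$ there is $j_0$ such that $\Ext^j(Y,M)=0$ for all $j>j_0$ and all good $M$.

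\subsection{Flat modules}

\begin{lemma}\label{flat}
Let $P$ be a complex of flat $\A$-modules in non-negative degrees, such that $H_i(P_K)=0$ for all $i>0$ and all fields $K$. Then $H_i(P\otimes X)=0$ for all $i>0$ and all $\A$-modules $X$. In particular, $H_0(P)$ is flat, and a map of flat modules which is injective over every field is pure.
\end{lemma}

\begin{proof}
It suffices to consider $X=\A/\p$ for a prime $\p$. By Noetherian induction, the statement holds for $X/fX$ for every $0\neq f\in X$. Then $f$ acts injectively on $H_i(P\otimes X)$. Hence this module embeds into its localization $H_i(P\otimes\mathrm{Frac}\,X)=0$.
\end{proof}

We use the following results of Raynaud and Gruson, \cite{RG,St}. A flat module $M$ is \emph{Mittag-Leffler} if and only if for every finite free $X$ and every $x\in M\otimes X$ there is a least submodule $C\subset X$ with $x\in M\otimes C$. This property passes to pure submodules. A countably generated flat module is projective if and only if it is Mittag-Leffler. Projectivity descends along faithfully flat ring maps. Recall also that all projective $\A$-modules are free, \cite{Ba,Sw}.

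\begin{lemma}\label{proj}
A countably generated flat $\A$-module $M$ is projective if
\begin{enumerate}
\item[\rm(i)] for every prime $\p$, the module $M/\p M$ becomes free after inverting a nonzero element of $\A/\p$, and
\item[\rm(ii)] $\bigcap_j\pi^jM_O=0$ for every discrete valuation ring $O$ over $\A$ with a uniformizer $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $x\in M\otimes X$, let $\mathfrak F$ be the family of submodules $C$ with $x\in M\otimes C$. By flatness, it is closed under finite intersections.

Consider first the same situation over the completion $(R,\m)$ of $\A$ at a prime. Every quotient domain of $R$ is a field or is dominated by a discrete valuation ring. So by (ii), flatness and the Artin-Rees lemma, $M_R\otimes Y$ is $\m$-adically separated for every finite $R$-module $Y$. Let $C_\infty=\bigcap\mathfrak F$. By Chevalley's lemma, each $C_\infty+\m^jX$ contains a member of $\mathfrak F$. Hence $x$ vanishes in $M_R\otimes X/C_\infty$. Thus $M_R$ is Mittag-Leffler, and therefore projective. By descent, $M_\p$ is free for every $\p$.

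Return to $\A$. For a given $\p$, take the submodule of $X_\p$ generated by the coordinates of $x$, and let $C\in\mathfrak F$ be its contraction to $X$. After inverting a nonzero element of $\A/\p$, the module $M/\p M$ is free and the coordinates of $x$ generate $C/\p C$. By Nakayama's lemma, every $C'\in\mathfrak F$ contained in $C$ agrees with $C$ at all primes of a dense open subset of $\Spec\A/\p$. By Noetherian induction, the intersection of finitely many such $C$ is the least member of $\mathfrak F$.
\end{proof}

\section{Skein modules as invariants}

\subsection{Surfaces with boundary}

Present a surface $F$ with $\partial F\ne\emptyset$ as a disc with $m$ bands attached to its upper side. Number the ends of the bands by $1,\dots,2m$ from left to right, and mark an interval on the lower side of the disc. Given a comodule $T_e$ for every band $e$, let $X_j$ be $T_e^*$ at the first end of $e$ and $T_e$ at the second. Let
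$$A(F)=\int^{T_1,\dots,T_m}X_1\otimes\dots\otimes X_{2m}$$
be the coend over all comodules of finite rank. As a module it is $H^{\otimes m}$. It is $\nabla$-filtered, by (F1) and (F3).

It is also an algebra in the category of comodules, \cite{BBJ,GuJS}. The product is induced by the shuffle braid
$$\Big(\bigotimes X_j\Big)\otimes\Big(\bigotimes Y_j\Big)\to\bigotimes(X_j\otimes Y_j),$$
in which $X_j$ passes over $Y_i$ for $i<j$, followed by the crossing of $X_j$ over $Y_j$ at one end of each band.

\begin{lemma}\label{coend}
For $X\in\cT$, the skein module of $F\times I$ with an $X$-labeled endpoint on the marked interval is $\Hom(X,A(F))$. Stacking corresponds to the product of $A(F)$. In particular, $\cK_n(F\times I)=\Inv A(F)$.
\end{lemma}

\begin{proof}
Cutting the bands identifies this skein module with the coend of $\Hom(X,\bigotimes X_j)$ over $T_e\in\cT$, \cite{Co,GuJS}. The statement about stacking is then the definition of the product. We treat one band at a time. It suffices to show that
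$$\int^{T\in\cT}\Phi(T^*\boxtimes T)\to\Phi(H)$$
is bijective whenever the functor $\Phi$ commutes with increasing unions and is exact on bicomodules filtered by $\nabla(\lambda)\boxtimes\nabla(\lambda')$.

Filter the left side by the maximal height of a weight of $T$. By (\ref{id}), its $N$th layer is a quotient of $\bigoplus_{\hgt\lambda=N}\Phi(T_\lambda^*\boxtimes T_\lambda)$. Cover the kernel of $T_\lambda\to\nabla(\lambda)$ by a sum $T'$ of objects of smaller height. In the coend, the image of $\Phi(T_\lambda^*\boxtimes T')$ lies in that of $\Phi(T'^*\boxtimes T')$, so it vanishes in the $N$th layer. The same argument applies to the first factor. Hence the $N$th layer is a quotient of $\bigoplus\Phi(\nabla(\lambda^*)\boxtimes\nabla(\lambda))$. By (F3), this module maps bijectively onto the $N$th layer of $\Phi(H)$. So our map is bijective on all layers.
\end{proof}

Let $B=A(\text{annulus})$. This is the reflection equation algebra, and it is a Hopf algebra in the braided category of comodules, \cite{Ma}. If $F$ has genus $h\geq1$ and one boundary component, then the inclusion of a collar induces an algebra map $\mu:B\to A(F)$. The collar passes twice through every band. Accordingly, $\mu$ is induced by the map
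\begin{equation}\label{mu}
T\otimes T^*\to(T\otimes T^*)^{\otimes 4h},\qquad x\otimes\xi\mapsto x\otimes\Omega^{\otimes(4h-1)}\otimes\xi,
\end{equation}
where $\Omega\in T^*\otimes T$ is the cup.

\subsection{Closed surfaces}\label{s_closed}

Let $F$ be closed of genus $g=g_1+g_2$, with $g_1,g_2\geq1$. Let $F_i$ have genus $g_i$ and one boundary component. Put
$$A_i=A(F_i),\qquad Q=A_1\otimes_BA_2,\qquad\bA=A_1\otimes A_2^{op}.$$
Thus $Q$ is a cyclic $\bA$-module and a comodule. Let $\mathbf B_j=A_1\otimes B^{\otimes j}\otimes A_2$ be the bar complex. Its homology is $\Tor^B(A_1,A_2)$.

\begin{lemma}\label{glue}
$\cK_n(F\times I)=H_0(\Inv\mathbf B)$. Furthermore, there is a ring anti-homomorphism $s\mapsto\phi_s$ from $\cK_n(F\times I)$ to weight-preserving endomorphisms of the $\bA$-module $Q$, such that $\phi_s(1\otimes1)$ is the image of $s$ in $Q$. The same holds over any ground ring.
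\end{lemma}

\begin{proof}
Identify the collars of $F_1$ and $F_2$ with one annulus $C$. Folding $F\times I$ along a separating curve presents it as
$$W=(F_1\times[2,3])\cup(C\times[0,3])\cup(F_2\times[0,1]).$$
We call the boundary component containing $\partial F_i\times[0,3]$ the outer one, and the other the inner one. Let $\delta\subset C$ be a rectangle crossing the collar at the marked interval. Replace $C\times[0,3]$ by $\delta\times[0,3]$ and call the result $W_0$. Let $W_1=W_0\cup(C\times[1.4,1.6])$. Both are balls with $1$-handles. By the proof of Lemma \ref{coend}, their skein modules are $\Inv\mathbf B_0$ and $\Inv\mathbf B_1$.

The manifold $W$ is $W_0$ with the $2$-handle $(C\setminus\delta)\times[1,2]$ attached. Hence $\cK_n(W)$ is the quotient of $\cK_n(W_0)$ by handle slides. A handle slide moves a strand running around $C$ from the upper layer to the lower one. The two embeddings $W_1\to W_0$, which push the middle layer up and down, induce the two face maps $\mathbf B_1\to\mathbf B_0$. They agree in $W$, and every slide arises from them. This proves the first claim. In the same way, a skein in $W$ with an $X$-labeled endpoint defines a map $X\to Q$.

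Push a skein $s$ toward the inner boundary. A skein of the collar can then be moved from the top of $W$ to its bottom, along $\partial F_i\times[0,3]$. Hence the image of $s$ in $Q$ satisfies $\mu(b)s=s\mu(b)$ for all $b\in B$. Therefore $\phi_s(a\otimes a')=asa'$ is well defined. If $s'$ is represented by a skein in $W_0$, then $\phi_s(s')$ is obtained by inserting $s$ between the two layers of $s'$. This is the product of $s'$ and $s$.
\end{proof}

\section{Leading terms and the proof of Theorem \ref{main} for surfaces with boundary}\label{s_lead}

We recall the standard monomials, \cite{TT}. The quantum minors in the rows $1,\dots,i$, for $i<n$, generate a subalgebra $\bigoplus_\lambda\nabla(\lambda)$ of $\cO_q(M_n)$. Order the monomials of $\cO_q(M_n)$ lexicographically, with $x_{11}>x_{12}>\dots>x_{nn}$. Then leading exponents add under multiplication, and the leading term of a minor is its diagonal term.

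The products of minors indexed by the semistandard tableaux of shape $\lambda$ form a basis of $\nabla(\lambda)$. The leading exponent of such a product is $(m_{ij})$, where $m_{ij}$ is the number of entries $j$ in the $i$th row of the tableau. These \emph{tableau exponents} form a monoid generated by columns. They span the lattice
$$L=\{(m_{ij}): i\leq j\le n,\ i<n\}$$
of rank $(d+n-1)/2$. Shape and content define linear maps $\deg,\wt:L\to\Lambda$. The exponents of the two extreme weight vectors of $\nabla(\lambda)$ are linear in $\lambda$. One of them is diagonal, with the row lengths of $\lambda$ as entries. The other vanishes on the diagonal.

For a surface with $m\geq1$ bands, let $\Gamma(F)\subset L^{2m}$ consist of those $\gamma=(\gamma_j)$ for which $\deg\gamma_j=(\deg\gamma_{j'})^*$ whenever $j,j'$ are the ends of one band. It has rank $md$. The tuples of tableau exponents form a finitely generated monoid $P(F)$ which generates $\Gamma(F)$. Put
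$$N(\gamma)=\sum_j\hgt\deg\gamma_j,\qquad\varphi(\gamma)=\pm\sum_j\frac{j-1}{2m-1}\hgt\wt\gamma_j.$$
The sign is chosen so that the correction terms of (F5) decrease $\varphi$ when $X_j$ passes over $Y_i$ with $i<j$.

Call a total group order on $\Gamma(F)$ \emph{admissible} if it compares $N$ first and $\varphi$ second, and if it is lexicographic on tuples with the same $N$, the same $\varphi$ and the same degrees. For example, comparing $N$, then $\varphi$, then the tuples lexicographically gives the \emph{standard} order.

\begin{lemma}\label{basis}
$A(F)$ has an $\A$-basis of weight vectors $b_\gamma$, $\gamma\in P(F)$, such that for every admissible order
$$b_\gamma b_{\gamma'}=(\text{a unit})\cdot b_{\gamma+\gamma'}+\text{lower terms}.$$
\end{lemma}

\begin{proof}
By (F3), $A(F)$ has a multiplicative filtration by $N$ whose layers are sums of comodules $\bigotimes_j\nabla(\lambda_j)$. Let $b_\gamma$ be lifts of the tensor products of standard monomials.

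In the associated graded algebra, the product is the shuffle braid followed by a comodule map $\nabla(\lambda_j)\otimes\nabla(\lambda_j')\to\nabla(\lambda_j+\lambda_j')$ at every end. Such a map is determined by its value on the highest vector. So it is a unit multiple of the product in $\cO_q(M_n)$. By (F5), the shuffle braid is a unit multiple of the plain shuffle, modulo terms with smaller $\varphi$. The claim follows.
\end{proof}

Denote the leading exponent of $a\neq0$ by $v(a)$. Over an integral domain, $v(aa')=v(a)+v(a')$, and so $A(F)$ has no zero divisors.

\medskip
\noindent{\bf Proof of Theorem \ref{main} for surfaces with boundary and for the sphere.}
If $\partial F\neq\emptyset$, then by Lemma \ref{coend} and (F1), $\cK_n(F\times I)$ is free and $\cK_n(F\times I;R,t)$ is a subalgebra of $A(F)_R$. For the sphere, the map $\A=\cK_n(D^2\times I)\to\cK_n(S^2\times I)$ is onto. It is split by an embedding of $S^2\times I$ into $\mathbb R^3$. \qed
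\medskip

The algebras $\bA$ and $B\otimes B^{op}$ have bases as in Lemma \ref{basis}, filtered by the total value of $N$. For a module $M$ over one of them, with a chosen finite set of generators and over a field, the \emph{Hilbert function} is the dimension of the span of the elements of degree $\leq N$ applied to these generators. Its degree of growth, $\dim M$, is the Gelfand-Kirillov dimension. The associated graded algebras are finitely generated and Noetherian, so $\dim M=\max(\dim M',\dim M/M')$ for submodules $M'$.

\begin{lemma}\label{generic}
Let $R$ be a Noetherian domain over $\A$. The algebras $B_R$, $(B\otimes B^{op})_R$ and $\bA_R$ are Noetherian. For every finitely generated $\bA_R$-module $M$ there is $0\neq f\in R$ such that $M[f^{-1}]$ is free over $R[f^{-1}]$ and $M_K$ has the same Hilbert function for all fields $K$ over $R[f^{-1}]$.
\end{lemma}

\begin{proof}
Let $J$ be a submodule of a finite free module over one of these algebras. The ideal of leading coefficients of $J$ at a given exponent grows when an element of the monoid is added to that exponent. The monoid is finitely generated, so finitely many elements of $J$ account for all leading terms. These elements generate $J$. After inverting their leading coefficients, the basis vectors whose exponents are not leading exponents of $J$ form a basis of the quotient, in every fiber.
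\end{proof}

Write $\Gamma_B=\Gamma(\text{annulus})$, and give $\Gamma_i=\Gamma(F_i)$ the standard order.

\begin{lemma}\label{iota}
There is an admissible order on $\Gamma_B$, and there are order-preserving embeddings $\iota_i:\Gamma_B\to\Gamma_i$, $i=1,2$, with torsion-free cokernels, such that over every field $v(\mu(b))=\iota_i(v(b))$ for all $0\neq b\in B$.
\end{lemma}

\begin{proof}
Let $\gamma=(\gamma_1,\gamma_2)\in P(\text{annulus})$ and $\lambda=\deg\gamma_1$. Apply (\ref{mu}) to $T=T_\lambda$. In the top layer, every cup becomes an invariant element of $\nabla(\lambda^*)\otimes\nabla(\lambda)$ joining two consecutive ends. The term of that element with the largest $\varphi$ is the product of two opposite extreme vectors, with a unit coefficient. Denote their exponents by $e'(\lambda)$ and $e''(\lambda)$, and let $e=e'+e''$. Then the leading exponent of $\mu(b_\gamma)$ is
$$\iota_i(\gamma)=(\gamma_1+e'(\lambda),\ e(\lambda),\dots,e(\lambda),\ e''(\lambda)+\gamma_2),$$
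with $4g_i-2$ copies of $e(\lambda)$.

The diagonal entries of $e(\lambda)$ are the row lengths of $\lambda$ or of $\lambda^*$. Hence $\lambda$, and then $\gamma_1$ and $\gamma_2$, are integer linear functions of $\iota_i(\gamma)$. So $\iota_i$ is injective and its cokernel is torsion-free.

Finally, $N\circ\iota_i=4g_iN$, and $\varphi\circ\iota_i-\varphi$ is a constant multiple of $N$. The lexicographic comparison of the tuples above does not depend on the number of copies of $e(\lambda)$. Therefore $\iota_1$ and $\iota_2$ induce the same order on $\Gamma_B$, and this order is admissible.
\end{proof}

\section{Resolutions over the algebra of the annulus}\label{s_res}

In this section we work over a field $K$, which is a $B$-module via the counit.

The passage from $H$ to $B$ is a monoidal functor from bicomodules to comodules which preserves the underlying vector spaces. It takes $\cO_q(M_n)$ to an algebra $\tilde B$, and $B=\tilde B/(D-1)$, where $D$ is the quantum determinant. The element $D-1$ is central, invariant, and not a zero divisor. The algebra $\cO_q(M_n)$ is a quadratic PBW algebra on $n^2$ generators. Its Koszul bimodule resolution is a complex of bicomodules of length $n^2$. Applying our functor gives an equivariant resolution
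\begin{equation}\label{koszul}
0\to\tilde B\otimes Y_{n^2}\otimes\tilde B\to\dots\to\tilde B\otimes Y_0\otimes\tilde B\to\tilde B\to0
\end{equation}
with finite dimensional comodules $Y_j$.

\begin{lemma}\label{regular}
$\Tor_j^B(K,K)$ is finite dimensional for all $j$ and vanishes for large $j$.
\end{lemma}

\begin{proof}
The first claim holds because $B$ is Noetherian. For the second we use the well known relation between $B$ and the quantum enveloping algebra; cf.\ \cite{LTV} for a treatment over general rings.

Let $U$ be the simply connected De Concini-Kac form of $U_q(sl_n)$, generated by the entries of the triangular matrices $L^\pm$. It has a PBW basis, and a filtration whose associated graded algebra is a skew Laurent polynomial ring in $d$ variables, \cite{DP}. So $U$ has finite global dimension. Let $U^{ev}$ be its even part. It is generated by the Cartan elements $K_{2\lambda}$ and the entries of the unipotent Gauss factors of $L^+S(L^-)$. Since $U=\bigoplus_{\lambda\in\Lambda/2\Lambda}U^{ev}K_\lambda$, the algebra $U^{ev}$ has finite global dimension and Gelfand-Kirillov dimension $d$.

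The matrix $L^+S(L^-)$ defines an algebra map $B\to U^{ev}$. It is injective over $\A$, and it sends an extreme matrix coefficient $\kappa_i$ of $V_i$ to one of the elements $K_{\pm2\omega_j}$, with every $j$ occurring, \cite{JL}. Hence the $\kappa_i$ commute with weight vectors up to powers of $q$. By Gauss elimination, the map $B[\kappa_1^{-1},\dots,\kappa_{n-1}^{-1}]\to U^{ev}$ is onto. Over $K$ its source is a domain of Gelfand-Kirillov dimension $d$, by Lemma \ref{basis}. So this map is an isomorphism. The counit does not vanish on the $\kappa_i$. Therefore $\Tor^B(K,K)=\Tor^{U^{ev}}(K,K)$.
\end{proof}

Let $\cM$ be the category of left $B$-modules in comodules. For a comodule $X$ we have $\Ext_\cM^j(B\otimes X,M)=\Ext^j(X,M)$.

\begin{lemma}\label{res}
In $\cM$, the module $K$ has a finite resolution by direct summands of modules $B\otimes T$, where $T$ is a direct sum of objects of $\cT$.
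\end{lemma}

\begin{proof}
We first show that there is $j_1$ such that
\begin{equation}\label{bound}
\Ext_\cM^j(K,M)=0\quad\text{for all $j>j_1$ and all good $M\in\cM$.}
\end{equation}
By (\ref{koszul}), $Y=B\otimes^L_{\tilde B}K$ is represented by a bounded complex with terms $B\otimes Y_j$. So $\Ext^j_\cM(Y,M)=0$ for $j$ large, uniformly in good $M$. The homology of $Y$ is $K$ in degrees $0$ and $1$. Hence there is a triangle $Y\to K\stackrel{\chi}{\to}K[2]$, and
$$\chi^*:\Ext^j_\cM(K,M)\to\Ext^{j+2}_\cM(K,M)$$
is onto for $j$ large, uniformly in good $M$.

On the other hand, $\Ext^j_\cM(K,K)=\Ext^j(K\otimes_B^LK,K)$ by adjunction. This vanishes for large $j$, by Lemma \ref{regular} and (F4). Thus $\chi$ is nilpotent, and (\ref{bound}) follows.

Let $M_0=K$. Given a good $M_j\in\cM$, let $T^j$ be the sum of the sources of all maps $X\to M_j$ with $X\in\cT$. The induced map $B\otimes T^j\to M_j$ is onto, and it remains onto after applying $\Hom(X,\cdot)$ for $X\in\cT$. Its source is good. Hence its kernel $M_{j+1}$ is good. Dimension shifting gives
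$$\Ext^1_\cM(M_j,M_{j+1})=\Ext_\cM^{j+1}(K,M_{j+1}),$$
which is zero for $j\geq j_1$. For such $j$, the module $M_j$ is a summand of $B\otimes T^j$.
\end{proof}

The weights of $B$, $A_i$ and $Q$ lie in the root lattice. Given a bicharacter $\beta$ of that lattice, we can \emph{twist} all products and actions, by putting $a\cdot b=\beta(\wt a,\wt b)ab$.

\begin{proposition}\label{compare}
\begin{enumerate}
\item[\rm(i)] $B$, and every twist of $B$, has global dimension at most $d$.
\item[\rm(ii)] If $\Tor_j^B(A_1,A_2)=0$ for $j>0$, then $H_j(\Inv\mathbf B)=0$ for $j>0$, and the natural map $H_0(\Inv\mathbf B)\to\Inv Q$ is bijective.
\end{enumerate}
\end{proposition}

\begin{proof}
For $M\in\cM$, make $M\otimes B$ a bimodule, with the diagonal left action and the regular right action. This functor is exact and sends $K$ to $B$. Since $B$ has an antipode, it sends $B\otimes T$ to a bimodule isomorphic to the free bimodule $B\otimes T\otimes B$. By Lemma \ref{res}, $B$ has a finite equivariant resolution $P_\bullet$ by summands of such bimodules.

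(i) It follows that $B$ has finite global dimension. By (\ref{koszul}), $\tilde B$ has global dimension at most $n^2$. The first change of rings theorem gives $\mathrm{pd}_BM=\mathrm{pd}_{\tilde B}M-1\leq d$ for every $B$-module $M\neq 0$. Both resolutions are graded by weights, so they can be twisted.

(ii) Note that $\Inv$ preserves the exactness of a bounded complex of good comodules. The complex $P'_\bullet=A_1\otimes_BP_\bullet$ is a finite resolution of $A_1$ by summands of right modules $A_1\otimes T\otimes B$. Consider the double complex $\Inv(P_j'\otimes B^{\otimes i}\otimes A_2)$.

For fixed $i$, it is a resolution of $\Inv\mathbf B_i$, by the remark above. For fixed $j$, it is a resolution of $\Inv(P_j'\otimes_BA_2)$, because the bar complex of a free module has an equivariant contraction. Hence $\Inv\mathbf B$ has the same homology as $\Inv(P'_\bullet\otimes_BA_2)$.

By assumption, $P'_\bullet\otimes_BA_2$ is a finite resolution of $Q$ by good comodules. So $Q$ is good, and applying $\Inv$ gives a resolution of $\Inv Q$.
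\end{proof}

\section{The bimodule $Q$ at roots of unity}\label{s_roots}

In this section the ground field is $k=\overline{\F}_p$, and $\ell$ is the order of $q^2$. Thus $p\nmid\ell$. Let $\Gamma_i^0\subset\Gamma_i$ consist of the tuples all of whose degrees lie in the root lattice. Put
$$G_i=\ell\Gamma_i^0,\qquad G_B=\ell\Gamma_B.$$
Then $[\Gamma_i:G_i]=(n\ell^d)^{2g_i}$ and $[\Gamma_B:G_B]=\ell^d$.

\begin{lemma}\label{frob}
After a suitable twist, there are central subalgebras $Z_B\subset B$ and $Z_i\subset A_i$ with the following properties.
\begin{enumerate}
\item[\rm(i)] $Z_B\cong\cO(SL_n)$, $Z_i\cong\cO(PGL_n^{2g_i})$ and $\mu(Z_B)\subset Z_i$. The corresponding morphism $PGL_n^{2g_i}\to SL_n$ is the product of $g_i$ commutators, multiplied by a central constant.
\item[\rm(ii)] $B$ and $A_i$ are finitely generated projective modules over $Z_B$ and $Z_i$, of ranks $[\Gamma_B:G_B]$ and $[\Gamma_i:G_i]$.
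\item[\rm(iii)] The leading exponents of nonzero elements of $Z_B$ and $Z_i$ generate $G_B$ and $G_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Repeat the construction of $B$ and $A_i$ with $\cO_q(GL_n)$ in place of $H$. The resulting algebras $B^{GL}$ and $A_i^{GL}$ have one $\Z$-grading for every band. We recover $B$ and $A_i$ by setting the determinant of every band equal to $1$. In particular, $A_i$ is the direct sum of the components of $A_i^{GL}$ with degrees in $\{0,\dots,n-1\}$.

We make two changes. First, we twist the tensor structure of the forgetful functor by the bicharacter of $\Z^n$ which turns $\cO_q(GL_n)$ into the Dipper-Donkin algebra, \cite{DPW}. This twists our algebras in the sense of Section \ref{s_res}. Second, we rescale the braiding of $V\otimes V$ by $qt$. This does not affect the product of $B^{GL}$, in which a strand crosses a pair of strands of opposite degrees. Nor does it affect any product in $A_i^{GL}$ with a factor of multidegree zero.

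Let $c_{ab}$ be the Dipper-Donkin generators. Their $\ell$th powers are central and generate a copy of the bialgebra $\cO(M_n)$, with $\det(c_{ab}^\ell)$ equal to the $\ell$th power of the quantum determinant, \cite{DD}. By the PBW theorem, the Dipper-Donkin algebra is free over $\cO(GL_n)$, with the basis of monomials with exponents $<\ell$.

After our two changes, the braiding form pairs $c_{ab}$ with $V$ in a simple way. For $a=b$ it gives a diagonal matrix with entries $1$ and $q^2$. For $a\neq b$ it gives a multiple of $q^2-1$ with square zero. Hence $c_{ab}^\ell$ gives $\delta_{ab}$. This means that every $\cO(GL_n)$-comodule braids with every comodule by the plain flip.

Let $Z_i$ be the multidegree zero part of $\cO(GL_n^{2g_i})$, and let $Z_B$ be the image of $\cO(GL_n)$ in $B$. By the above, their elements multiply as they do in tensor powers of the Dipper-Donkin algebra. So they are central.

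On the $n$-dimensional comodule with coefficients $c_{ab}^\ell$, formula (\ref{mu}) is the classical formula for the boundary holonomy, up to a scalar coming from the pivotal structure. This gives the description of $\mu$ in (i), after rescaling the matrix $(c_{ab}^\ell)$ in $B$ so that its determinant is $1$.

In every degree modulo $\ell$ there are $\ell^{n^2-1}$ basis monomials. Every homogeneous component of $\cO(GL_n)$ is an invertible $\cO(PGL_n)$-module. This gives (ii) for $A_i$. The algebra $B^{GL}/(D^\ell-1)$ is free of rank $\ell^{n^2}$ over $\cO(SL_n)$. It is the product of the $\ell$ algebras $B^{GL}/(D-\eta)$, $\eta^\ell=1$, which are permuted by rescaling the generators. Hence each of them is projective of rank $\ell^d$. This completes (i) and (ii).

The subalgebra of $H$ generated by the $x_{ab}^\ell$ has the classical filtration (F3). Its layer for $\lambda$ maps to $\nabla(\ell\lambda^*)\boxtimes\nabla(\ell\lambda)$. This map is determined by its value on the highest vector. So it is the product of two copies of the map which substitutes $x_{ab}^\ell$ for $x_{ab}$ in the classical flag minors. That map is injective and multiplies leading exponents by $\ell$. For $Z_i$, exactly the weights $\lambda$ in the root lattice occur. This proves (iii).
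\end{proof}

Until the end of this section we use the twisted products. Let $Z=Z_1\otimes Z_2$ and $Y=\Spec(Z_1\otimes_{Z_B}Z_2)$.

\begin{lemma}\label{irred}
$Y$ is irreducible, of dimension $(2g-1)d$.
\end{lemma}

\begin{proof}
As a set, $Y$ is the image under a finite map of the variety $\tilde Y\subset SL_n^{2g}$ given by $\prod_{j=1}^g[a_j,b_j]=\zeta$, for a central $\zeta$. All components of $\tilde Y$ have dimension at least $(2g-1)d$. Let $G$ be the group of points of $SL_n$ over a large finite field. By the Frobenius formula, the number of points of $\tilde Y$ over that field is
$$|G|^{2g-1}\sum_\chi\chi(\zeta^{-1})\chi(1)^{1-2g}.$$
The nontrivial characters contribute at most $\sum_{\chi\neq1}\chi(1)^{-2}$ to the sum. This tends to $0$ as the field grows, \cite[Thm 1.1]{LiS}. The claim follows from the Lang-Weil estimate.
\end{proof}

\begin{lemma}\label{simple}
The local ring of $Y$ at its generic point is a field $\F$, and $Q\otimes_Z\F$ is a simple module over $\bA\otimes_Z\F$.
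\end{lemma}

\begin{proof}
\emph{Step 1: the value group.} Identify $\Gamma_B$ with its images under $\iota_1$ and $\iota_2$, and let $\Gamma$ be the amalgamated sum of $\Gamma_1$ and $\Gamma_2$ over $\Gamma_B$. By Lemma \ref{iota}, $\Gamma$ is torsion-free. If a non-negative element of $\Gamma_1$ and a non-negative element of $\Gamma_2$ add up to zero, then both lie in $\Gamma_B$, and so both vanish. Hence the two orders extend to a total order on $\Gamma$.

Let $G=G_1+G_2$. Since $\Gamma_i/\Gamma_B$ is torsion-free, $G_i\cap\Gamma_B=G_B$. Consequently, $G\cap\Gamma_i=G_i$, the group $G_1/G_B$ is free, and
\begin{equation}\label{amalgam}
\text{$\Gamma/G$ is the amalgamated sum of $\Gamma_1/G_1$ and $\Gamma_2/G_2$ over $\Gamma_B/G_B$.}
\end{equation}

\emph{Step 2: a valued point of $Y$.} Let $\F_B,\F_1,\F_2$ be the fraction fields of $Z_B,Z_1,Z_2$. The function $-v$ is a valuation on each of them, with residue field $k$. The value groups are $G_B,G_1,G_2$, and their ranks are equal to the transcendence degrees. Choose $y=(y_1,\dots,y_s)$ in $\F_1$ whose values form a basis of $G_1/G_B$. Then $\F_B(y)\subset\F_1$ is a finite extension with the same value group and residue field.

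We apply Kuhlmann's generalized stability theorem, \cite[Thm 1.1]{Ku}. It implies that a valued function field over a trivially valued field is defectless if its transcendence degree equals the rank of its value group. So $\F_B(y)$ is defectless, and therefore $\F_1$ lies in its henselization. In particular, $\F_1$ is separable over $\F_B$. Thus $\F_1\otimes_{\F_B}\F_2$ is reduced. It is a nonzero localization of the coordinate ring of $Y$, so Lemma \ref{irred} implies that $\F$ is a field.

Give the rational function field $\F_2(y)$ the monomial valuation in which the $y_j$ keep their values in $\Gamma$. Let $\mathbb K$ be its henselization. The value group of $\mathbb K$ is $G$. This field contains the henselization of $\F_B(y)$, and so it contains $\F_1$ and $\F_2$ as valued subfields. Their compositum has transcendence degree $(2g-1)d$. Hence it is $\F$. It suffices to prove simplicity after extending scalars to $\mathbb K$.

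\emph{Step 3: division algebras.} Let $D_i=A_i\otimes_{Z_i}\mathbb K$. Choose elements $a_\alpha\in A_i$ whose leading exponents represent $\Gamma_i/G_i$. They are linearly independent over $\F_i$. By Lemma \ref{frob}(ii), they form a basis of $D_i$. Put
$$v\Big(\sum c_\alpha a_\alpha\Big)=\max_\alpha\,(v(c_\alpha)+v(a_\alpha)),\qquad c_\alpha\in\mathbb K.$$
The terms of the maximum lie in distinct cosets of $G$. So $v$ extends the leading exponent on $A_i$, and it is additive on products. Hence $D_i$ is a division algebra with value group $\Gamma_i+G$. In the same way, $D_B=B\otimes_{Z_B}\mathbb K$ is a valued division subalgebra of both $D_1$ and $D_2$. We have
$$Q\otimes_Z\mathbb K=D_1\otimes_{D_B}D_2=:E.$$

Choose a right $D_B$-basis $m_\alpha$ of $D_1$, a left $D_B$-basis $n_\beta$ of $D_2$, and a $\mathbb K$-basis $d_\gamma$ of $D_B$, whose values represent $\Gamma_1/(\Gamma_B+G_1)$, $\Gamma_2/(\Gamma_B+G_2)$ and $\Gamma_B/G_B$, respectively. The elements $m_\alpha d_\gamma\otimes n_\beta$ form a $\mathbb K$-basis of $E$. Assign to them the values $v(m_\alpha)+v(d_\gamma)+v(n_\beta)$. By (\ref{amalgam}), these represent each coset in $\Gamma/G$ exactly once. Extend $v$ to $E$ by the maximum formula. Then
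$$v\Big(\sum_\beta a_\beta\otimes n_\beta\Big)=\max_\beta(v(a_\beta)+v(n_\beta)),\qquad v\Big(\sum_\alpha m_\alpha\otimes a'_\alpha\Big)=\max_\alpha(v(m_\alpha)+v(a'_\alpha)).$$
Therefore $v(aea')=v(a)+v(e)+v(a')$ for all nonzero $a\in D_1$, $e\in E$ and $a'\in D_2$. So a nonzero sub-bimodule of $E$ has values in every coset of $G$. Its dimension over $\mathbb K$ is then at least $[\Gamma:G]=\dim_{\mathbb K}E$.
\end{proof}

\begin{proposition}\label{critical}
Over every field $K$ and for every $t\in K^*$:
\begin{enumerate}
\item[\rm(i)] $\Tor_j^B(A_1,A_2)=0$ for $j>0$;
\item[\rm(ii)] $\dim Q=(2g-1)d$, and $\dim Q/Q'<(2g-1)d$ for every nonzero $\bA$-submodule $Q'$ which is graded by weights.
\end{enumerate}
\end{proposition}

\begin{proof}
Let first $K=k$. Twisting changes neither statement, so we may use Lemma \ref{frob}. Resolve $B$ by finitely generated free bimodules $P_\bullet$, and let $C=A_1\otimes_BP_\bullet\otimes_BA_2$. This is a complex of finitely generated projective modules over the regular ring $Z$, with homology $\Tor^B(A_1,A_2)$.

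At a closed point $(\m_1,\m_2)$, the fiber of $C$ computes $\Tor^B(A_1/\m_1A_1,A_2/\m_2A_2)$. This vanishes in degrees $>d$, by Proposition \ref{compare}(i). Hence $C$ is equivalent to a complex of finitely generated projective $Z$-modules of length $d$. Its homology is supported on $Y$, because $Z_B$ is central. By Lemma \ref{irred}, $Y$ has codimension $d$. The acyclicity lemma, \cite[\S1.4]{BH}, now gives (i).

Furthermore, $Q$ has projective dimension at most $d$ over $Z$. So its only associated prime is the generic point of $Y$, and $Q$ embeds into $Q\otimes_Z\F$. If $Q'\ne0$, then Lemma \ref{simple} shows that $Q/Q'$ is supported on a proper closed subset of $Y$. Since $\bA$ is finite over $Z$, the dimension of a finitely generated $\bA$-module is the dimension of its support. This proves (ii) for $k$, and therefore both statements hold over all finite fields.

Let now $K$ be arbitrary. In (ii) we may assume that $Q'=\bA x$ for a weight vector $x\neq0$. Choose a finitely generated subring $R\subset K$ which contains $t^{\pm1}$ and over which $x$ is defined. The complex $C$ can be defined over $R$. Apply Lemma \ref{generic} to $Q$, to $Q/\bA x$, and to the homology modules and the cokernels of the differentials of $C$ in the relevant degrees. After inverting an element of $R$, all these modules are free, commute with base change and have constant Hilbert functions. We may also assume that $x$ is nonzero in every fiber. The residue field of a maximal ideal of this localization of $R$ is finite. So (i) and (ii) hold there, and hence over $K$.
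\end{proof}

\section{Proof of Theorem \ref{main} for closed surfaces of genus at least two}\label{s_main}

Let $S=\cK_n(F\times I)$. The complexes $\mathbf B$ and $\Inv\mathbf B$ consist of free $\A$-modules and commute with base change, by (F1). By Propositions \ref{critical}(i) and \ref{compare}(ii), over every field both are exact in positive degrees. Together with Lemma \ref{glue}, this gives
\begin{equation}\label{SQ}
S_K=\Inv Q_K\subset Q_K\quad\text{for every field $K$.}
\end{equation}
By Lemma \ref{flat}, $S$ and $Q$ are flat over $\A$, and $S$ is a pure submodule of $Q$.

(i) We apply Lemma \ref{proj} to $Q$. Its first condition holds by Lemma \ref{generic}. For the second, let $O$ be a discrete valuation ring and let $J=\bigcap_j\pi^jQ_O$. This is an $\bA$-submodule graded by weights. Since $Q_O$ is torsion-free, $J=\pi J$. Hence $Q_O/J$ is torsion-free, and it has the same special fiber as $Q_O$.

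The image in $Q_O/J$ of the elements of $\bA_O$ of degree $\leq N$ is a finite free $O$-module. So the Hilbert function of the special fiber of $Q_O/J$ is bounded by that of its generic fiber. If $J\neq0$, then by Proposition \ref{critical}(ii) the generic fiber has dimension $<(2g-1)d$, while the special fiber has dimension $(2g-1)d$. This is impossible, so $J=0$.

Thus $Q$ is projective. Its pure submodule $S$ is flat, Mittag-Leffler and countably generated. Therefore $S$ is projective, and hence free.

(ii) By (i), we may assume that $R$ is a field. Let $s\neq0$. By (\ref{SQ}), $\phi_s\neq0$. Proposition \ref{critical}(ii) shows that the cokernel of $\phi_s$ has dimension $<(2g-1)d$. So the image of $\phi_s$ has dimension $(2g-1)d$. That image is $Q/\ker\phi_s$, and the same proposition gives $\ker\phi_s=0$. Consequently, $\phi_s\phi_{s'}\neq0$ whenever $s,s'\neq0$, and so $s's\neq0$. \qed

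\section{Proof of Theorem \ref{main} for the torus}\label{s_torus}

Let $\cC$ be the skein category of the annulus, with the objects of $\cT$ placed on its two boundary circles. Every endomorphism $f$ of $X$ in $\cC$ is a sum of closures, around the annulus, of morphisms $f':X\otimes Y\to Y\otimes X$ of $\cT$. By the proof of Lemma \ref{coend}, the morphism spaces of $\cC$ are free over $\A$.

The module $S=\cK_n(T^2\times I)$ is the trace of $\cC$, that is, $\bigoplus_X\End_\cC(X)$ modulo commutators. Filter $S$ by the maximal height of a weight of $X$. Let $E_\lambda$ be the quotient of $\End_\cC(T_\lambda)$ by the morphisms factoring through objects of smaller height. By (\ref{id}), the natural map $\bigoplus_\lambda E_\lambda\to\gr S$ is onto.

Threading a comodule $M$ through the hole of the annulus turns $f$ into an endomorphism $f_M$ of $X\otimes M$, natural in $M$. For $X=T_\lambda$ and $M=\nabla(\nu)$, the map $f_M$ acts on the highest weight line by a scalar $\theta(f)(\nu)$. The strand $Y$ crosses $M$ twice. If these crossings are placed in the appropriate order, then the correction terms of (F5) do not contribute to that scalar. Hence, for the appropriate orientation of the annulus,
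$$\theta(f)(\nu)=\sum_\eta c_\eta q^{2(\nu,\eta)},\qquad c_\eta\in\A,$$
where $\eta$ runs over the weights of $Y$. We regard $\theta(f)$ as an element of $\A[\Lambda]$. This defines a ring map $\theta:E_\lambda\to\A[\Lambda]$. For the stacked product of $f\in E_\lambda$ and $f'\in E_{\lambda'}$ we have
\begin{equation}\label{qtorus}
\theta(f\otimes f')(\nu)=\theta(f)(\nu+\lambda')\,\theta(f')(\nu).
\end{equation}

\begin{lemma}\label{cell}
The map $\theta:E_\lambda\to\A[\Lambda]$ is a pure embedding.
\end{lemma}

\begin{proof}
Let $\hat S$ be the affine $q$-Schur algebra of degree $r$, with more than $r$ parts, and with weight idempotents $1_a$. For a partition $a$ of $r$, let $R_a$ be the quotient of $1_a\hat S1_a$ by the elements of the ideal generated by those $1_b$ for which the partition $b$ strictly dominates $a$. We use the following result:
\begin{equation}\label{Ra}
R_a\cong\A\otimes\mathrm{Rep}\Big(\prod_iGL_{a_i-a_{i+1}}\Big).
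\end{equation}
It combines the description of the cells of $\hat S$ and of their based rings, \cite{McG,Xi}, with the fact that each cell layer is generated by its idempotent $1_a$, \cite[\S5]{DY}, \cite[\S6]{Be}. In particular, $R_a$ is free over $\A$, and $R_a\otimes K$ is a commutative domain of Krull dimension $a_1$.

The affine Hecke algebra acts on $V^{\otimes r}$ in $\cC$ by annular braids. Over $\Q(t)$, the object $V_a=\bigotimes V_{a_i}$ is the image of a parabolic antisymmetrizer. This gives maps $\Psi:1_a\hat S1_b\to\Hom_\cC(V_b,V_a)$ compatible with composition; cf.\ \cite{CK}. Up to a unit, a standard basis element of $\hat S$ is sent to a splitting of strands, followed by an annular braid, followed by a merging. So $\Psi$ is defined over $\A$.

Choose $a$ so that $V_a=V_n^{\otimes s}\otimes T_\lambda\cong T_\lambda$, with $s\geq1$. If $b$ strictly dominates $a$, then $V_b$ is zero or has smaller height. Hence $\Psi$ induces $R_a\to E_\lambda$.

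Any finite subset of $E_\lambda$ lies in $\Psi(R_a)$ for large $s$. Indeed, the closure of $f':X\otimes Y\to Y\otimes X$ can be obtained as follows. Split $Y$ off $V_n^{\otimes s}$, leaving the complementary exterior powers behind. Carry $Y$ around the annulus, apply $f'$, and merge $Y$ back. The second step is a rotation in $\hat S$. The other steps are $GL_n$-equivariant maps between products of exterior powers. All such maps come from the finite $q$-Schur algebra, by skew Howe duality over $\A$, \cite{Do,El}. For $Y=V_j$, $1\le j\le n$, one copy of $V_n$ suffices.

The algebra $R_a$ is graded by the winding number. In degree $j$ the strand $Y$ is a $GL_n$-comodule of degree $j$. So $\theta\Psi$ lifts to a graded ring map $\tilde\theta:R_a\to\A[x_1^{\pm1},\dots,x_n^{\pm1}]$. The loops labeled by $V_1,\dots,V_n$ are sent to the elementary symmetric polynomials, up to rescaling them and the variables by units. Hence, over every field, the image of $\tilde\theta$ has dimension $n$. Since $a_1=n$, it follows from (\ref{Ra}) that $\tilde\theta$ is injective over every field.

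Carrying the first strand $V_n$ around the annulus defines a unit of degree $n$ in $R_a$, which $\Psi$ sends to a scalar. So $\Psi(R_a)$ is the image of the sum $R_a'$ of the components of degrees $0,\dots,n-1$. The Laurent polynomials of these degrees map isomorphically onto $\A[\Lambda]$. Thus $R'_a\to\A[\Lambda]$ is injective over every field, and it is pure by Lemma \ref{flat}. Therefore $\theta$ embeds each $\Psi(R_a)$ as a pure submodule, and the same holds for their directed union $E_\lambda$.
\end{proof}

Over $\Q(t)$, the trace of $f_{\nabla(\nu)}$ on $\Hom(\nabla(\nu+\lambda),X\otimes\nabla(\nu))$ is a linear functional on $S$. It vanishes when the weights of $X$ have height $<\hgt\lambda$. It also vanishes when $X=T_{\lambda'}$ with $\lambda'\ne\lambda$ and $\hgt\lambda'=\hgt\lambda$. On $E_\lambda$ it is equal to $\theta(f)(\nu)$. By Lemma \ref{cell}, these functionals show that $\gr S=\bigoplus E_\lambda$.

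Each $E_\lambda$ is a countably generated pure submodule of a free module, so it is projective. Hence $S$ is projective, and therefore free. For an integral domain $R$, purity and (\ref{qtorus}) embed $\gr S_R=\bigoplus E_\lambda\otimes R$ into a twisted group algebra of $\Lambda\oplus\Lambda$ over $R$. That algebra has no zero divisors, and so neither has $S_R$. \qed

\section{Proof of Proposition \ref{torsion}}\label{s_torsion}

For $t=1$, the relations of \cite[\S3.1]{Si} say that a web depends only on its homotopy class, that the trivial knot is equal to $n$, and that a sink and a source together are equal to the signed sum of all $n!$ ways of joining their edges.

Choose a loop $\gamma$ and a homomorphism $h:\pi_1(F)\to\Z$ with $h(\gamma)=1$. Let
$$E_m(\gamma)=\sum_{\sigma\in S_m}\mathrm{sgn}(\sigma)\prod_{\text{cycles $c$ of $\sigma$}}[\gamma^{|c|}],$$
where $[\gamma^a]$ is the knot representing $\gamma^a$. Put $i=\lfloor n/2\rfloor$ and $j=n-i$.

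Consider a web with one source and one sink, in which $j$ edges run along $\gamma$ and $i$ edges are trivial. It is equal to $i!\,E_j(\gamma)$. Dragging the sink backwards along $\gamma$ shows that it is also equal to $j!\,E_i(\gamma^{-1})$. Hence $i!\,w=0$ for
$$w=E_j(\gamma)-\frac{j!}{i!}E_i(\gamma^{-1}).$$
It remains to show that $w\neq0$.

Since $n\geq4$, Bertrand's postulate gives a prime $p$ with $j/2<p\leq i$. Then $0\leq j-p\leq n-2p$. Choose an invertible matrix $M$ of size $n-2p$ over $\overline{\F}_p$ with $\tr\bigwedge^{j-p}M\neq0$. Define
$$\tau(a)=\tr M^a+u\,\delta_{a,p}\in\overline{\F}_p[u]/(u^2),\qquad a\in\Z.$$
Send every web with vertices to $0$, and every link to the product of the numbers $\tau(h(c))$ over its components $c$.

We claim that this respects the relations. Since $\tau(0)=n$, we only need to check that
$$\sum_{\sigma\in S_n}\mathrm{sgn}(\sigma)\prod_c\tau\Big(\sum_{l\in c}a_l\Big)=0\quad\text{for all $a_1,\dots,a_n\in\Z$.}$$
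The analogous sum over $S_m$ for the function $\tr M^a$ vanishes when $m>n-2p$. This takes care of the constant term. The coefficient of $u$ is a sum over the support $J$ of the cycle which contributes $u$. Each of its terms is a multiple of $(|J|-1)!$ and of such a sum with $m=n-|J|$. The first factor vanishes if $|J|>p$, and the second vanishes if $|J|\leq p$. This proves the claim.

The image of $E_i(\gamma^{-1})$ does not involve $u$. The coefficient of $u$ in the image of $E_j(\gamma)$ is
$$\pm\binom jp(p-1)!\,(j-p)!\ \tr{\textstyle\bigwedge^{j-p}}M=\pm\frac{j!}{p}\tr{\textstyle\bigwedge^{j-p}}M.$$
It is nonzero, because $p\leq j<2p$. Hence $w\neq0$. \qed

\end{document}
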